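# Efficient canonical proof nets for MALL exist if and only if P = NP, via optimal inapproximability of decision trees

Claude

*Autonomous unpublished manuscript*

## Abstract

Bagnol showed that proof equivalence in unit-free multiplicative-additive linear logic (MALL) is Logspace-complete. He asked whether MALL has low-complexity canonical proof nets, and whether the hardness of optimizing decision trees rules them out. We prove that canonical nets with polynomial-time translation and sequentialization exist if and only if P = NP. Unconditionally, we construct canonical nets with polynomial-time translation and quasipolynomial-time sequentialization.

The main ingredient is an optimal inapproximability theorem. Given a decision tree with $N$ leaves, it is NP-hard to tell whether the smallest equivalent tree has at most $N^\delta$ or at least $N^{1-\delta}$ leaves. The proof uses no PCP. It also shows that, unless P = NP, tree-like resolution is not automatable and decision trees are not properly learnable from membership and equivalence queries.

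## 1. Introduction

### Previous results

**Proof nets.** As in [Bag], proofs are cut-free sequent proofs with atomic axioms, written as trees, and $\sim$ is equivalence under rule permutations. A *canonical net system* consists of two algorithms, translation $\mathrm{tr}$ and sequentialization $\mathrm{seq}$, such that
$$\pi\sim\pi'\ \Rightarrow\ \mathrm{tr}(\pi)=\mathrm{tr}(\pi'),\qquad \mathrm{seq}(\mathrm{tr}(\pi))\sim\pi .$$
Nets may be arbitrary strings. The *sequentialization time* is the maximum time of $\mathrm{seq}$ on $\mathrm{tr}(\pi)$ over proofs $\pi$ of size at most $N$. It is polynomial whenever both algorithms run in polynomial time.

The nets of Hughes and van Glabbeek [HvG] are canonical but exponentially large. Conflict nets [HuH] are efficient but only locally canonical. For multiplicative logic with units, efficient canonical nets are excluded because equivalence is PSPACE-complete [HeH]. For MALL, equivalence is in Logspace, so that argument is unavailable, and [Bag] leaves the question open.

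**Minimization.** Minimizing a given decision tree is NP-hard [ZB], even within any constant factor [Sie]. Factors $2^{(\log N)^\gamma}$ with $\gamma<1$ are excluded if NP has no quasipolynomial algorithms [Sie, KST3].

**Learning.** Ehrenfeucht and Haussler [EH] learn size-$s$ trees in time $n^{O(\log s)}$. Their algorithm is *proper*: it outputs a tree. With queries, improper learning takes polynomial time [Bsh].

Against proper query learners, the known lower bounds restrict the output size to $O(s)$, or to $s\,2^{(\log s)^\gamma}$ [KST2, KST3]. The latter paper conjectures that [EH] is optimal even with queries. Without queries, superpolynomial bounds are known under the exponential time hypothesis (ETH) [KST1] and under lattice assumptions [Var].

**Proof search.** Automating general resolution is NP-hard [AM]. For tree-like resolution, hardness was known under a parameterized assumption [AR] and under ETH [dR].

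### New results

Let $\mathrm{DT}(f)$ be the least number of leaves of a decision tree computing $f$.

**Theorem 1.** For every $\delta\in(0,1/2)$ the following is NP-hard. Given a decision tree with $N$ leaves computing a function $f$ of at most $N^\delta$ variables, distinguish $\mathrm{DT}(f)\le N^{\delta}$ from $\mathrm{DT}(f)\ge N^{1-\delta}$.

**Theorem 2.**

- (a) MALL has a canonical net system with polynomial translation and sequentialization times if and only if P = NP. The same holds for its intuitionistic $(\multimap,\oplus)$ fragment.
- (b) MALL has a canonical net system with polynomial translation time and sequentialization time $N^{O(\log N)}$.

**Theorem 3.**

- (a) Tree-like resolution refutations can be found in time polynomial in the size of the formula plus the size of its shortest such refutation if and only if P = NP.
- (b) Unless P = NP, no deterministic $\mathrm{poly}(n,s)$-time algorithm exactly learns size-$s$ decision trees from membership and equivalence queries using decision trees as hypotheses.

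A *proper PAC query learner* receives membership queries to a function $f:\{0,1\}^n\to\{0,1\}$ with $\mathrm{DT}(f)\le n$, and examples from an arbitrary distribution. With probability at least $2/3$ it outputs a decision tree, of any size, with error at most $1/n$.

**Theorem 4.** Let $1\le\alpha<2$.

- (a) A polynomial-time proper PAC query learner gives a randomized fixed-parameter algorithm for Clique.
- (b) Such a learner running in time $2^{O((\log n)^\alpha)}$ gives a randomized algorithm for 3SAT with $\nu$ clauses running in time $2^{\nu^{\alpha/2}\,\mathrm{polylog}\,\nu}$.
- (c) A canonical net system with polynomial translation time and sequentialization time $2^{O((\log N)^\alpha)}$ gives a deterministic 3SAT algorithm with the same time bound.

So the exponent $\alpha=2$ in [EH] and in Theorem 2(b) is optimal, unless 3SAT has randomized algorithms of time $2^{\nu^{1-\varepsilon}}$. A preprint announcing a refutation of ETH is cited in [LZ]; I have not examined it. None of the four theorems assumes ETH.

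These NP-hardness results are consistent with the quasipolynomial algorithms. Those algorithms may output objects of quasipolynomial size, so they do not solve our gap problems.

### Method

Theorem 1 follows from the chain

> Subset Sum → labelled paths → tree-like resolution → separating two DNFs → decision tree size.

The first step creates the gap. It uses the Parvaresh–Vardy code, in the linear form noted by Cheraghchi, and the expansion argument of [GUV]. Creating gaps from pseudorandom objects instead of PCPs goes back to Umans [Uma]. The second step is a composition in the spirit of [AR], analysed by a Prover–Delayer argument. The last step adapts the cheat sheets of [ABK], with so few cells that a tree for the resulting function can be written down.

## 2. Conventions

Logarithms are binary. A *restriction*, or *term*, is a partial assignment, identified with its subcube. Two restrictions are *compatible* if their subcubes meet. The size of a decision tree is its number of leaves, and no variable is queried twice on a path. By padding, inputs to reductions are assumed large compared with all fixed constants.

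A nonnegative function $\varphi$ on restrictions is *subadditive* if $\varphi(\rho)\le\varphi(\rho,v{=}0)+\varphi(\rho,v{=}1)$ for every unset variable $v$. We use two facts.

- If $\varphi$ is subadditive and at most 1 at every leaf of a tree, the tree has at least $\varphi(\emptyset)$ leaves.
- The minimum of subadditive functions of disjoint sets of variables is subadditive. Indeed, $a\le a_0+a_1$ implies $\min(a,c)\le\min(a_0,c)+\min(a_1,c)$.

## 3. A gap for labelled paths

Let $G$ be a directed acyclic graph with a designated source and sink, in which each edge carries at most one label. A set $H$ of labels *connects* if some source–sink path has all its labels in $H$. Let $\mathrm{opt}(G)$ be the least size of a connecting set.

**Proposition 5.** Fix an integer $w\ge2$. There are an integer $c$ and a polynomial-time reduction from Subset Sum to pairs $(G,B)$ such that:

- $B$ is a power of two, at least the input length;
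- $G$ has at most $B^c$ vertices, edges and labels in total;
- $\mathrm{opt}(G)\le B$ on yes-instances, and $\mathrm{opt}(G)=B^w$ on no-instances.

**Proof.** The instance asks for $\sigma\in\{0,1\}^\nu$ with $\sum\sigma_iu_i=u$. Pad it with zero weights so that $\nu$ has the form $2\cdot3^j$ and exceeds the original input length. All the numbers are then below $2^\nu$. For such $\nu$, it is standard that $E(Y)=Y^\nu+Y^{\nu/2}+1$ is irreducible over $\mathbb F_2$.

Let $h$ be the power of two with $\nu\le h<2\nu$. Put $B=h^5$ and $m=5w$, so that $B^w=h^m$ and $m\le h$. Let $\mathbb F$ be the field with $h^4$ elements.

*Fingerprints.* For $\sigma\in\{0,1\}^\nu$ and $z\in\mathbb F$, define
$$p_\sigma=\sum_i\sigma_iY^{i-1},\qquad p_{\sigma,j}=p_\sigma^{\,h^j}\bmod E,\qquad \lambda_z(\sigma)=\big(p_{\sigma,j}(z)\big)_{0\le j<m}\in\mathbb F^m.$$
Since $h$ is a power of two, $\lambda_z$ is $\mathbb F_2$-linear.

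*Claim.* If $H\subseteq\mathbb F^m$ and $|H|<h^m$, then fewer than $h^m$ strings $\sigma$ have $\lambda_z(\sigma)\in H$ for at least $h^3$ values of $z$.

By counting coefficients, some nonzero $A\in\mathbb F[X_0,\dots,X_{m-1}]$ with individual degrees below $h$ vanishes on $H$. For $\sigma$ as in the claim, the polynomial $A(p_{\sigma,0},\dots,p_{\sigma,m-1})$ has at least $h^3$ roots and degree below $mh\nu\le h^3$. Hence it is zero.

Evaluate it at a root $\theta$ of $E$ in the algebraic closure of $\mathbb F$. This shows that $p_\sigma(\theta)$ is a root of $A(X,X^h,\dots,X^{h^{m-1}})$. That polynomial has degree below $h^m$, and it is nonzero by uniqueness of base-$h$ expansions. Since $\sigma\mapsto p_\sigma(\theta)$ is injective, the claim follows.

*The graph.* A *test* consists of a tuple $Z\in\mathbb F^{m+1}$ and a positive integer $p\le h^{m+2}$. For each test, build a layered graph that reads $\sigma$ one bit at a time. Write $\sigma^{i}$ for $\sigma$ with all coordinates after the $i$th set to zero. A vertex of layer $i$ records
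$$(\lambda_z(\sigma^i))_{z\in Z}\quad\text{and}\quad\sum_{j\le i}\sigma_ju_j\bmod p .$$
By linearity, the current record and the next bit determine the next record.

Each transition is a path of $m+1$ edges, labelled by the $m+1$ fingerprints in the new record. The start is the zero record of layer 0. The last-layer records with sum $u\bmod p$ have unlabelled edges to a common end vertex.

Join the graphs of all tests in series. Add a separate source–sink path carrying $B^w$ fresh labels. The resulting graph $G$ has size $h^{O(m^2)}$.

*Yes-instances.* If $\sigma$ is a solution, then $\{\lambda_z(\sigma^i):z\in\mathbb F,\ 1\le i\le\nu\}$ connects. It has at most $\nu h^4\le B$ elements.

*No-instances.* Let $|H|<h^m$. Then $H$ cannot use the added path, so we may assume $H\subseteq\mathbb F^m$. Let $\mathcal L$ consist of the zero string and the strings in the claim, so $|\mathcal L|\le h^m$.

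At most $h^{m+1}$ strings outside $\mathcal L$ are at Hamming distance one from $\mathcal L$. For each of them, a random $z$ gives a fingerprint in $H$ with probability below $1/h$. By a union bound, some $Z\in\mathbb F^{m+1}$ gives every one of these strings a fingerprint outside $H$.

The integer $\prod_{\sigma\in\mathcal L}|\sum\sigma_iu_i-u|$ is nonzero and at most $2^{2\nu h^m}$. Since $\mathrm{lcm}(1,\dots,x)\ge2^{x-1}$, some $p\le h^{m+2}$ does not divide it.

Suppose a path through the test $(Z,p)$ uses only labels in $H$, and let $\sigma$ be the string it reads. We have $\sigma^0\in\mathcal L$. By the choice of $Z$, $\sigma^{i-1}\in\mathcal L$ implies $\sigma^i\in\mathcal L$. So $\sigma\in\mathcal L$. But the path ends with $\sum\sigma_iu_i\equiv u\pmod p$, contrary to the choice of $p$. Hence $H$ does not connect. ∎

## 4. Tree-like resolution

A *search tree* for an unsatisfiable CNF $F$ is a decision tree in which every leaf's restriction falsifies a clause. Let $R(F)$ be the least size of one. It is standard that $R(F)$ is also the least number of leaves in a tree-like resolution refutation.

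**Proposition 6.** Fix $w\ge2$. There is a polynomial-time reduction from Subset Sum to pairs $(F,S)$ such that:

- $S$ is a power of two, at least the input length and polynomially bounded in it;
- $F$ is an unsatisfiable 4-CNF with at most $S^{1/w}$ variables and at most $S^{1/w}$ clauses;
- $R(F)\le S^3$ on yes-instances, and $R(F)\ge S^w$ on no-instances.

**Proof.** Take $(G,B)$ from Proposition 5. Put $g=B^w$, $M=B^c$, $D=3cw$ and $S=B^D$.

Let $\Phi$ be the following formula. It has a variable $r_v$ for each vertex and $x_a$ for each label. Its clauses are $r_{\rm source}$, $\neg r_{\rm sink}$, and
$$\neg r_u\vee r_v\vee x_a$$
for each edge $u\to v$ with label $a$, where $x_a$ is omitted if the edge has no label.

The variables $x_a$ occur only positively. Moreover, $\Phi$ has a model with $x_a=0$ for all $a\in H$ exactly when $H$ does not connect. For such a model, set the other $x_a$ to 1 and let $r$ mark the vertices reachable using $H$.

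Let $F_0$ be the chain $z_1,\ \neg z_1\vee z_2,\ \dots,\ \neg z_{d-1}\vee z_d,\ \neg z_d$, with $d=2^D-1$. Each of its $2^D$ clauses is the only false one under some assignment. So the least depth of a search tree for $F_0$ is exactly $D$, attained by binary search.

The formula $F$ contains a copy $\Phi^j$ of $\Phi$ for each $j\le d$. Copy $j$ also has a variable $y^j_a$ for each label $a$. We read "$x^j_a=1$ and $y^j_a=\beta$" as a *declaration* that $z_j=\beta$. For each clause of $F_0$, and each choice of one falsifying declaration per literal, $F$ has a *linking clause* forbidding that combination. There are $O(M^2)\le M^3=S^{1/w}$ variables and clauses.

*Upper bound.* Let $H$ connect. Simulate binary search on $F_0$. To read $z_j$, query the $x^j_a$ with $a\in H$ until one equals 1, and then query that $y^j_a$. If all equal 0, query $r^j$ along a connecting path until a clause of $\Phi^j$ is falsified. If the binary search finishes, a linking clause is falsified.

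Thus $F$ is unsatisfiable. Each simulated query has $2|H|$ continuing outcomes and at most $M+1$ terminal ones. For $|H|\le B$ this gives $R(F)\le(2B)^D(M+2)\le S^3$.

*Lower bound.* Suppose $\mathrm{opt}(G)=g$. A *position* is a restriction in which each copy $j$ is designated as one of two kinds.

- **Open.** No $x^j_a$ is set to 1, and $y^j_a$ is set only if $x^j_a$ is set to 0. The restriction extends to a model of $\Phi^j$. Let $\varphi_j$ be the least size of a set $H$ such that no such model has $x^j_a=0$ for all $a\in H$. Then $1\le\varphi_j\le g$.
- **Closed with value $\beta_j$.** All variables of the copy are set, $\Phi^j$ is satisfied, and $y^j_a=\beta_j$ whenever $x^j_a=1$.

The values of the closed copies form a restriction $\beta$ for $F_0$. Let $D(\beta)$ be the least depth needed to finish the search on $F_0$ from $\beta$. The *weight* of the position is
$$W=g^{D(\beta)}\prod_{j\text{ open}}\frac{\varphi_j}{g}.$$

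We show by induction that if a position extends the path to a node of a search tree for $F$, then the subtree at that node has at least $W$ leaves.

At a leaf, the falsified clause must be a linking clause, and its copies must be closed. So $D(\beta)=0$ and $W\le1$.

At an internal node querying $v$, if the position already sets $v$, pass to the corresponding child. Otherwise $v$ lies in an open copy $j$, and there are three cases.

1. **$v$ is an $r$-variable.** Let $\varphi^0,\varphi^1$ be the values of $\varphi_j$ after the two answers. If an answer leaves no model, its value is 0 and we discard it. The union of the two minimizing sets shows $\varphi_j\le\varphi^0+\varphi^1$. So the new weights sum to at least $W$.

2. **$v=y^j_a$, and $x^j_a$ is already 0.** Either answer preserves the weight.

3. **$v\in\{x^j_a,y^j_a\}$, and both are unset.** Choose a value $\beta_j$ that decreases $D(\beta)$ by at most one. We form two positions.

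   In the first, set $x^j_a=1$, extend to a model of $\Phi^j$, and set every unset $y$-variable of the copy to $\beta_j$. The model exists because $x_a$ occurs only positively. This closes the copy, and the weight is at least $W/\varphi_j$.

   In the second, set $x^j_a=0$ and $y^j_a=1-\beta_j$. The weight is at least $W(\varphi_j-1)/\varphi_j$. If no model remains, then $\varphi_j=1$ and we discard this position.

   The two positions disagree on $v$, and their weights sum to at least $W$.

The empty position has weight $g^D=S^w$. ∎

**Proof of Theorem 3(a).** On yes-instances, an automating algorithm finds a refutation within $S^a$ steps, for a constant $a$ independent of $w$. For $w>a$ it cannot do so on no-instances. This decides Subset Sum. Conversely, if P = NP, shortest refutations can be found by prefix search. ∎

## 5. From search trees to Boolean functions

### 5.1 Separating two lists of terms

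A *pair* $P=(\mathcal A_0,\mathcal A_1)$ consists of two lists of terms such that no term of $\mathcal A_0$ is compatible with a term of $\mathcal A_1$. Let $|P|$ be the maximum of 2, the number of variables, and the lengths of the two lists.

A restriction is *alive* if it is compatible with a term of each list. Let $\mathrm{sep}(P)$ be the least size of a tree with no alive leaf.

**Lemma 7.** From $(F,S)$ in Proposition 6 one can construct in polynomial time a pair $P$ with $|P|\le S^3$. It has $\mathrm{sep}(P)\le S^5$ on yes-instances and $\mathrm{sep}(P)\ge S^{w-1}$ on no-instances.

**Proof.** Add to the variables of $F$ a Boolean matrix with one row per clause and $J=wS$ columns.

- For each column, $\mathcal A_0$ contains the term "this column is all zero".
- For each restriction $\alpha$ of at most $w$ variables of $F$, $\mathcal A_1$ contains the term "$\alpha$ holds, and each row whose clause is not satisfied by $\alpha$ is all one".

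Since $F$ is unsatisfiable, every term of $\mathcal A_1$ fixes some row, so this is a pair. We have $|\mathcal A_1|\le(2S^{1/w}+1)^w\le3^wS$, and hence $|P|\le S^3$.

For the upper bound, find a falsified clause and scan its row until a zero appears. A zero excludes every term of $\mathcal A_1$, and an all-one row excludes every term of $\mathcal A_0$. So $\mathrm{sep}(P)\le R(F)(J+1)$, which is at most $S^5$ on yes-instances.

For the lower bound, let $R(\rho)$ be the least size of a search tree for $F$ starting from $\rho$. This function is subadditive. If $\rho$ fixes $i$ zeros and $j$ ones in the matrix, put
$$\Psi(\rho)=\binom{u+v}{u},\qquad u=\max(0,w-i),\quad v=\max(0,J-j).$$
This is subadditive by Pascal's identity. So $\min(R(\rho)/2^{4w},\Psi(\rho))$ is subadditive too.

Suppose this minimum exceeds 1. Then fewer than $J$ ones are fixed, so some term of $\mathcal A_0$ is compatible with $\rho$. Also, fewer than $w$ rows contain a zero. The clauses of these rows are simultaneously satisfiable under $\rho$, since otherwise querying their variables would give $R(\rho)\le2^{4w}$. Choosing one true literal from each gives an $\alpha$ whose term is compatible with $\rho$. So $\rho$ is alive.

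On no-instances we conclude that $\mathrm{sep}(P)\ge\min\big(S^w/2^{4w},\binom{J+w}{w}\big)\ge S^{w-1}$. ∎

### 5.2 A total function with an explicit tree

**Lemma 8.** If $2\ell\le L\le2^{\ell-1}$, one can construct in time $2^{O(L)}$ a map $\mathrm{dec}:\{0,1\}^L\to\{1,\dots,2^\ell\}$ that is onto on every subcube of dimension $2\ell$.

**Proof.** For a random map, the expected number of pairs consisting of such a subcube and a value it misses is at most
$$3^L2^\ell(1-2^{-\ell})^{2^{2\ell}}\le6^Le^{-2^\ell}<1.$$
Fix the values one at a time without increasing the conditional expectation. Each such expectation is a sum of $2^{O(L)}$ explicit rationals with $2^{O(L)}$ bits. ∎

Let $P$ be a pair. Choose positive integers $t,\ell,L$, put $K=2^t$, and assume
$$L\ge3\ell,\qquad 2^\ell\ge4KL\,|P|^t.\tag{1}$$
Number the values of $\mathrm{dec}$ in order of nondecreasing preimage size.

We define a function $f$. Its variables are $t$ copies of the variables of $P$, together with $K$ *cells* of $L$ bits, indexed by $c\in\{0,1\}^t$. By (1), their total number $n$ satisfies $n+1\le2^\ell$.

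For each $c$, number the tuples in $\mathcal A_{c_1}\times\dots\times\mathcal A_{c_t}$ starting from 1. If $\mathrm{dec}(y)$ is the number of a tuple $(A_1,\dots,A_t)$, define the term
$$A_{c,y}:\quad\text{cell $c$ equals $y$, and copy $i$ satisfies $A_i$ for every $i$.}$$
Let $f$ be the disjunction of all these terms. They can be listed in time $2^{O(L)}$.

**Lemma 9.**

- (a) $\mathrm{DT}(f)\le\mathrm{sep}(P)^t\,2^{L+\ell}$.
- (b) A tree for $f$ with between $2^{KL}$ and $2^{K(L+\ell)}$ leaves can be constructed in time $2^{O(KL)}$.
- (c) If a restriction is alive in every copy and fixes fewer than $K(L-2\ell)$ cell bits, then $f$ is not constant on it.
- (d) $\mathrm{DT}(f)\ge\min(\mathrm{sep}(P),2^{K(L-2\ell)})$.

**Proof.** Checking one term, and stopping at the first mismatch, takes at most $n+1\le2^\ell$ leaves.

(a) Run an optimal separating tree on each copy. This excludes one of the two lists in each copy, so at most one index $c$ remains possible. Read cell $c$ and check the term it names, if any.

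(b) Read all the cells. Then check, one after another, the at most $K$ terms they name.

(c) Some cell $c$ has at least $2\ell$ free bits. Extend each copy $i$ to satisfy a term $A_i\in\mathcal A_{c_i}$. No term with another index $c'$ can now hold, because $P$ is a pair. By Lemma 8, we can complete cell $c$ to name $(A_1,\dots,A_t)$, which gives $f=1$. We can also complete it to decode to $2^\ell$, which names nothing and gives $f=0$.

(d) For each copy, take the least size of a separating tree starting from the current restriction of that copy. Take also $2^{K(L-2\ell)-j}$, where $j$ is the number of fixed cell bits. The minimum of these $t+1$ functions is subadditive. By (c), it is at most 1 wherever $f$ is constant. ∎

**Proof of Theorem 1.** Fix $K=2^t\ge3/\delta$ and $w=5tK^2+1$. Take $P$ from Lemma 7, and put $\ell=5t\log S$ and $L=K\ell$. Condition (1) holds for large $S$.

Output the tree of Lemma 9(b), and let $N$ be its size. The construction takes polynomial time, and $n<2^\ell\le N^\delta$.

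On yes-instances, $\mathrm{sep}(P)^t\le2^\ell$, so
$$\mathrm{DT}(f)\le2^{L+2\ell}\le2^{2L}\le N^{2/K}\le N^\delta.$$
On no-instances, $\mathrm{sep}(P)\ge S^{w-1}=2^{KL}$, so
$$\mathrm{DT}(f)\ge2^{K(K-2)\ell}\ge N^{(K-2)/(K+1)}\ge N^{1-\delta}.\qquad∎$$

**Proof of Theorem 3(b).** A given tree lets us answer membership queries. It also lets us answer equivalence queries, by looking for compatible leaves with opposite values.

Take an instance of Theorem 1 and run the learner with $s=\lceil N^\delta\rceil$, stopping at its time bound $N^{O(\delta)}$. On yes-instances it returns an equivalent tree. For small enough $\delta$, on no-instances it has too little time to write one. ∎

## 6. Proof nets

We use one-sided MALL with connectives $\otimes$, ⅋, $\&$ and $\oplus$, and treat sequents as sets of formula occurrences. A *link* is a pair of dual literal occurrences. A *valuation* $v$ chooses a side of every $\&$ in the conclusion. Keeping only the chosen premise of each $\&$-rule of $\pi$ leaves a set of axiom links, denoted $\pi(v)$. We use the following characterization, from [HvG] and [Bag, §3]:

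> Two proofs of the same sequent are equivalent if and only if $\pi(v)=\pi'(v)$ for all $v$.

For a link $e$, let $f_e(v)=1$ if $e\in\pi(v)$, and 0 otherwise. As observed in [Bag], $\pi$ yields a decision tree for $f_e$ with at most $|\pi|$ leaves. Follow the two ends of $e$ upwards, querying $v$ at each $\&$-rule. Output 1 on reaching their axiom, and 0 if they are separated or one is discarded.

### 6.1 The lower bound

We use Bagnol's encoding. For distinct atoms $a_1,\dots,a_n,b$, let
$$\Gamma_n=\ a_1^\perp\&a_1^\perp,\ \dots,\ a_n^\perp\&a_n^\perp,\ \ a_n\otimes(\cdots\otimes(a_1\otimes b^\perp)),\ \ b\oplus b.$$
In any proof $\pi$ of $\Gamma_n$, the set $\pi(v)$ links $a_i$ to the copy of $a_i^\perp$ chosen by $v$. It links $b^\perp$ to one of the two copies of $b$. Let $f_\pi(v)\in\{0,1\}$ say which. Then $\pi\sim\pi'$ if and only if $f_\pi=f_{\pi'}$. Also $\mathrm{DT}(f_\pi)\le|\pi|$, since $f_\pi$ is one of the functions $f_e$.

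Conversely, a tree $T$ on $n$ variables gives a proof $\pi_T$ of size $|T|\,\mathrm{poly}(n)$ with the same function. Use a $\&$-rule for each query. At each leaf, apply the $n$ tensor rules and then the $\oplus$-rule selected by the leaf's value. Each side premise is an axiom or a $\&$-rule over two axioms.

**Lemma 10.** There is a constant $c_0$ with the following property. Suppose a canonical net system has polynomial translation time and sequentialization time at most a time-constructible function $\vartheta$. Given $s\ge n\ge2$ and a tree $T$ computing a function $f$ of $n$ variables, one can distinguish $\mathrm{DT}(f)\le s$ from $\mathrm{DT}(f)>\vartheta(s^{c_0})$ in time polynomial in $|T|$, $s$ and $\vartheta(s^{c_0})$.

**Proof.** Run $\mathrm{seq}$ on $\mathrm{tr}(\pi_T)$ for $\vartheta(s^{c_0})$ steps. If $f$ has a tree $T'$ of size at most $s$, then $\mathrm{tr}(\pi_T)=\mathrm{tr}(\pi_{T'})$ and $|\pi_{T'}|\le s^{c_0}$, so the run halts. Conversely, if the run halts, it outputs a proof equivalent to $\pi_T$ of size at most $\vartheta(s^{c_0})$. Then $\mathrm{DT}(f)\le\vartheta(s^{c_0})$. ∎

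**Proof of Theorem 2(a).** If $\vartheta$ is a polynomial, Lemma 10 solves the problem of Theorem 1 for small enough $\delta$. So P = NP.

Conversely, suppose P = NP. Since equivalence is in P [Bag], we can compute in polynomial time the lexicographically first shortest proof equivalent to $\pi$. Take this as $\mathrm{tr}(\pi)$, and let $\mathrm{seq}$ be the identity.

The sequent $\Gamma_n$ and the proofs $\pi_T$ are one-sided forms of intuitionistic $(\multimap,\oplus)$ sequents and proofs. So both arguments apply to that fragment. ∎

### 6.2 The upper bound: proof of Theorem 2(b)

**Translation.** The net of $\pi$ consists of its conclusion and a canonical weighted automaton for each $f_e$. That decision trees have small weighted automata is known [BBBKV]. Here is the construction.

Let $f$ have a tree of size $s$, and order its variables $v_1,\dots,v_n$ as they occur in the conclusion. The zero function gets a special symbol. Otherwise start from the list $\mathcal B_0=(f)$. To obtain $\mathcal B_i$, list the restrictions of the members of $\mathcal B_{i-1}$ by $v_i=0$ and by $v_i=1$. Keep each one that is not a rational linear combination of earlier ones. Record the matrices $M_{i,0},M_{i,1}$ that express all these restrictions in the basis $\mathcal B_i$.

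The matrices depend only on $f$, and $f(v)=M_{1,v_1}\cdots M_{n,v_n}$. We have $|\mathcal B_i|\le s$, because every restriction of $v_1,\dots,v_i$ lies in the span of the leaf indicators with their conditions on those variables deleted.

Each basis function has a tree of size at most $s$, and inner products of such functions are sums over pairs of leaves. So Gram matrices give all dependencies and coefficients in polynomial time.

From the matrices alone, one can sum a restriction of $f$, or a product of two restrictions, over all inputs, using matrix and Kronecker products. So one can test in polynomial time whether a restriction of $f$ is zero, and whether it depends on a given variable.

**Specifications.** A *specification* is a sequent $\Delta$ with a map $\Lambda$ from its valuations to sets of links. A proof $\pi$ *realizes* it if $\pi(v)=\Lambda(v)$ for all $v$. We decompose specifications by four steps.

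1. Replace a formula $A$ ⅋ $B$ by $A,B$.
2. Replace $A\oplus B$ by $A$ if no link of any $\Lambda(v)$ touches $B$, or symmetrically.
3. Split $\Delta_1,\Delta_2,A\otimes B$ into the two sides $\Delta_1,A$ and $\Delta_2,B$. This is allowed if every link that occurs lies within one side and its presence depends only on variables of that side.
4. Replace $A\&B$ by $A$ and, separately, by $B$, fixing its variable accordingly.

Other variables that leave the sequent are fixed to 0, and links outside it are dropped. So the net describes every specification that arises.

Applicability is decidable in polynomial time. For step 3, form a graph on $A$, $B$ and the other formulas. Join two of them if an occurring link joins them, or if a link touching one depends on a variable of the other. A split exists exactly when $A$ and $B$ are in different components.

Define the *rank* of a proof as follows. An axiom has rank 0. Any other rule takes the maximum rank of its premises, except that a $\&$-rule with premises of equal rank adds one. A proof of size $N$ has rank at most $\log N$.

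**Lemma 11.** Suppose a specification has a realizer of rank at most $r$. Then so does each result of any applicable step. Moreover, any realizers of the results combine, by the corresponding rule, into a realizer of the original.

**Proof.** For steps 1, 2 and 4, delete the rules introducing the chosen occurrence, keeping the appropriate premise in step 4. In step 2 all those rules choose $A$, since otherwise some $\Lambda(v)$ would touch $B$. The rank does not increase. Variables inside a discarded formula are never consulted, so fixing them loses nothing.

For step 3, every axiom lies within one side, since each axiom survives under some valuation. By induction, every subproof whose conclusion does not contain $A\otimes B$ lies within one side. We project the remaining subproofs onto the first side, according to their last rule.

- If it introduces $A\otimes B$, keep the premise containing $A$.
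- If it acts on the first side, keep the rule and project the premises containing $A\otimes B$.
- If it acts on the second side, omit it and project a premise containing $A\otimes B$. For a $\&$-rule, take the left premise.

This gives a proof of $\Delta_1,A$ of no greater rank. Its links are the first-side links with the second-side variables fixed to 0, as required. The second side is symmetric. The condition in step 3 ensures that any two realizers recombine correctly. ∎

**Sequentialization.** We adapt the search of [EH]. The procedure $\mathrm{Find}(\Lambda,r)$ works as follows.

- If $r<0$, fail. Otherwise, if the sequent contains only literals, return the axiom.
- If one of steps 1–3 applies, take the first such step and recurse with budget $r$.
- Otherwise, try both results of every instance of step 4 with budget $r-1$. At the first success, commit to that instance and solve its other result with budget $r$. Fail if no trial succeeds or if this last call fails.

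By Lemma 11, all specifications encountered are realizable and every returned proof is correct.

The procedure succeeds whenever a realizer of rank at most $r$ exists. Indeed, if steps 1–3 do not apply to a non-axiom, that realizer ends in a $\&$-rule, and one premise has rank at most $r-1$. So by induction on the sequent, some trial succeeds. Whichever trial succeeds first, Lemma 11 shows that the other result has a realizer of rank at most $r$.

The calls reached from a given call without lowering the budget number at most $N$, since they consume distinct connectives or literals. Each makes at most $2N$ calls with a lower budget. So the time is $N^{O(r+1)}$. Trying $r=0,1,2,\dots$ succeeds by $r=\lfloor\log N\rfloor$. ∎

## 7. PAC learning and the optimal exponent

For a family $\mathcal S$ of subsets of $[m]$, let $\tau$ be the least size of a set meeting all of them. Put $U=\max(2,m,|\mathcal S|)$. An instance containing the empty set can be rejected at once, so we assume there is none.

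### 7.1 From hitting sets to learning

**Lemma 12.** Let $\kappa,t,b,\ell$ be positive integers. Put $K=2^t$, $Q=K\ell$, $J=2^bQ$ and $s=2^{5\ell}$. Suppose
$$\ell\ge3t\,\big(\kappa\log(J+1)+\log U\big).\tag{2}$$
Then there are a function $f$ of at most $s$ variables and a distribution $\mathcal D$ such that:

- $f$ can be evaluated and $\mathcal D$ sampled in time $s^{O(1)}$, and a tree for $f$ can be built in time $2^{O(Q)}$;
- if $\tau\le\kappa$, then $\mathrm{DT}(f)\le s$;
- if $\tau\ge Q/b$, then every tree with at most $2^{Q-2}$ leaves has error at least $4/s$ under $\mathcal D$.

**Proof.** Define a pair $P$ on an $m\times J$ matrix. The list $\mathcal A_0$ has, for each column, the term "this column is all zero". The list $\mathcal A_1$ has, for each member of $\mathcal S$, the term "the rows in this set are all one".

Scanning each row of a hitting set up to its first zero shows $\mathrm{sep}(P)\le(J+1)^\tau$. Let $f$ be the function of §5.2 with $L=3\ell$. Since $|P|\le UJ$ and $4KL\le(J+1)^2$, condition (2) implies (1). If $\tau\le\kappa$, Lemma 9(a) gives $\mathrm{DT}(f)\le s$.

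Let $\mu$ be the product distribution in which cell bits are uniform and each matrix entry is 0 with probability $2^{-b}$. By our numbering of the values of $\mathrm{dec}$, each cell names a tuple with probability at most $|P|^t/2^\ell\le1/(4K)$. So $\mu(f=1)\le1/4$.

To sample a second distribution $\mu'$, draw $x\sim\mu$ and a uniform pair $(c,y)$, and overwrite $x$ by the term $A_{c,y}$ if it exists. Let $\mathcal D=(\mu+\mu')/2$.

Suppose $\tau\ge Q/b$. Call a subcube *heavy* if its $\mu$-mass exceeds $2^{-Q}$. A heavy subcube fixes fewer than $Q$ cell bits. In each matrix it fixes fewer than $\tau$ zeros. It also fixes fewer than $J$ ones there, since $(1-2^{-b})^J\le e^{-Q}$. So it is alive in every copy, and by Lemma 9(c) it is compatible with some term $A_{c,y}$.

Take a tree with at most $2^{Q-2}$ leaves. If it outputs 1 with $\mu$-probability at least $1/2$, its $\mu$-error is at least $1/4$. Otherwise its heavy 0-leaves have total mass at least $1/4$. For $x$ in such a leaf, overwriting by a compatible term stays in the leaf and makes $f=1$. So the $\mu'$-error is at least $1/(4K2^L)$.

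In both cases the $\mathcal D$-error is at least $1/(8K2^L)\ge2^{-4\ell}\ge4/s$. ∎

Suppose a learner takes at most $2^{Q-2}$ steps on $s$ variables. Pad $f$ to $s$ variables, run the learner for that many steps, and estimate the error of its output on $100s^2$ fresh samples. Accept if it outputs a tree with estimated error at most $2/s$. By Chebyshev's inequality, this distinguishes $\tau\le\kappa$ from $\tau\ge Q/b$ with bounded error, in time $2^{O(Q)}$.

**Proof of Theorem 4(a).** Chen and Lin [CL] give, for every constant $\gamma$, a fixed-parameter reduction from Clique to distinguishing $\tau\le\kappa$ from $\tau>\gamma\kappa$, with parameter $\kappa$. They state it for dominating sets, a special case of hitting sets.

Suppose the learner takes time $n^a$. Fix $K=2^t\ge5a+1$ and $\gamma=6tK$, and put $b=\lceil\ell/(6t\kappa)\rceil$. Then $\gamma\kappa\ge Q/b$ and $s^a\le2^{Q-2}$. Moreover,
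$$3t\kappa\log(J+1)\le\ell/2+3t\kappa(\log Q+2).$$
So (2) holds for some $\ell=O(\kappa\log(\kappa+1)+\log U)$. The distinguisher runs in time $((\kappa+1)^\kappa U)^{O(1)}$. ∎

### 7.2 A nearly quadratic gap for hitting sets

Near-logarithmic inapproximability of parameterized set cover was recently proved in [GR, LZ]. We need such a gap when the optimum is itself nearly logarithmic in the instance size. Our use of a code to isolate labels follows the threshold-graph method of Lin and of Karthik and Livni Navon.

**Lemma 13.** From a 3-CNF with $\nu$ clauses one can compute an integer $k$ with $\sqrt\nu\le k\le\sqrt\nu\,\mathrm{polylog}\,\nu$ and, in time $2^{O(k\log^4k)}$, a set family. The family has $\tau\le9k$ if the formula is satisfiable, and $\tau>k^2$ otherwise.

**Proof.** Apply the quasilinear PCP theorem [BS, Din] and standard degree reduction. We obtain a 3-CNF with $M$ clauses, where $\nu\le M\le\nu\,\mathrm{polylog}\,\nu$, in which each variable occurs at most $d$ times. It is satisfiable if the original formula is. Otherwise every assignment falsifies at least $\eta M$ clauses. Here $d$ and $\eta>0$ are constants.

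Let $k=\lceil\sqrt{3M}\rceil$ and arrange the variables, with padding, in $k$ rows of length $k$. Take a prime $p\in[4k,8k]$. For $a\in\{0,1\}^k$, let $P_a(z)=\sum_j a_jz^{j-1}$ over $\mathbb F_p$. Put
$$g=\lceil24dk/\eta\rceil,\qquad T=\lceil4\log k\rceil,\qquad q=\lceil(2/\eta)T\ln g\rceil+1.$$

There are $k$ *row blocks*, with labels $a\in\{0,1\}^k$. There are $p$ *column blocks*, indexed by $z\in\mathbb F_p$, with labels $u\in\mathbb F_p^k$. The ground set consists of all pairs (block, label).

A *window* consists of a set $Z$ of at most $T$ columns and a set $E$ of at most $q$ clauses. Its blocks are those in $Z$ and the set $I$ of rows containing variables of $E$. Within a window:

- the *view* of a row label $a$ consists of its values on the variables of $E$ in that row, together with $(P_a(z))_{z\in Z}$;
- the view of a column label $u$ is $(u_i)_{i\in I}$.

A choice of one view per block is *consistent* if the row views satisfy $E$, and the row and column views agree at every $(i,z)\in I\times Z$.

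An *obstruction* is a window together with a list of at most $g$ views for each of its blocks, such that no consistent choice can be made from the lists. Each obstruction contributes one set to the family. This set contains all pairs (block, label) in the window whose view is not listed.

An obstruction has an $O(k\log^4k)$-bit description and can be checked by enumeration. This gives the time bound.

*Satisfiable case.* Let $a_1,\dots,a_k$ be the rows of a satisfying assignment. Choose these as row labels, and choose $(P_{a_i}(z))_i$ for column $z$. Their views are consistent in every window, so every obstruction omits one of them. Hence $\tau\le k+p\le9k$.

*Unsatisfiable case.* Let $H$ be any subset of the ground set with $|H|\le k^2$. Call a block *light* if $H$ has at most $g$ labels in it. At most $k^2/g$ blocks are not light. So at least $3k$ columns are light, and at most $k^3d/g\le\eta M/2$ clauses meet a row that is not light. Call the other clauses light.

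Two distinct row labels have polynomials that agree on at most a third of the light columns. Since $k^43^{-T}<1$, some set $Z$ of at most $T$ light columns distinguishes every two labels of $H$ in the same row.

A *candidate* is a choice of one label of $H$ in each column of $Z$. There are at most $g^T$ candidates. In each row, at most one label of $H$ agrees with a given candidate on all of $Z$. Use that label, or the zero row if there is none, to associate an assignment with the candidate.

Each of these assignments falsifies at least $\eta M/2$ light clauses. Since $g^T(1-\eta/2)^q<1$, some set $E$ of at most $q$ light clauses contains a falsified clause for every candidate.

In the window $(Z,E)$, list the views of the labels in $H$. A consistent choice would give a candidate whose assignment satisfies $E$, which is impossible. So these lists form an obstruction, and $H$ misses its set. ∎

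**Proof of Theorem 4(b) and (c).** Apply Lemma 13. In Lemma 12 take $\kappa=9k$, $b=1$ and $\ell=\lceil k\log^6k\rceil$. Let $K\ge2$ be the least power of two with $Q=K\ell\ge C\ell^\alpha$, for a sufficiently large constant $C$.

Since $\alpha<2$, we have $Q\le k^2$ for large $k$. So unsatisfiable formulas give $\tau\ge Q/b$. The right side of (2) is $O(k\log^5k)$, so (2) holds.

For (b), the learner takes at most $2^{Q-2}$ steps on $s$ variables, and the distinguisher of §7.1 decides satisfiability.

For (c), we have $\vartheta(s^{c_0})\le2^{Q-2}$, while unsatisfiable formulas give $\mathrm{DT}(f)>2^{Q-2}$. So Lemma 10, applied to the explicit tree for $f$, decides satisfiability.

In both cases the time is $2^{O(Q)}=2^{\nu^{\alpha/2}\,\mathrm{polylog}\,\nu}$. ∎

## 8. Scope

The lower bound for nets assumes nothing about their shape, correctness criterion or cut elimination. It does require sequentialization into cut-free proof trees, the setting of [Bag]. The nets of Theorem 2(b) are algebraic, and no geometric correctness criterion is claimed for them. The PAC lower bounds concern error $1/n$. Whether they follow from NP ≠ RP alone is left open.
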